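\documentclass[10pt,oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage[a4paper]{geometry}
\usepackage{amsthm,amssymb}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Ga}{\mathbb{G}_{a}}
\newcommand{\Gm}{\mathbb{G}_{m}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\ML}{\mathrm{ML}}
\newcommand{\Spec}{\mathrm{Spec}}

\begin{document}

\title{Strong cancellation for complements of very general hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the complement of a very general hypersurface of degree at least five in a complex projective space of any dimension, and more generally in any complex projective variety, has the strong cancellation property. The same holds for quartics in all but possibly seven dimensions. It follows from the proof that these complements are not algebraically elliptic in the sense of Gromov.
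\end{abstract}
\maketitle

\section*{Introduction}

The Cancellation Problem for a complex affine variety $U$ is to decide whether the existence of an isomorphism $U\times\A^{m}\simeq Z\times\A^{m}$ for some $m\geq1$ implies that $Z$ is isomorphic to $U$. One says that $U$ has the \emph{strong} cancellation property if every such isomorphism lies over an isomorphism $U\simeq Z$. By a theorem of Iitaka and Fujita \cite{IF}, this property holds when $U$ has nonnegative logarithmic Kodaira dimension, and Dry\l o \cite{Dr} extended it to varieties which are not covered by images of the affine line. These criteria settle the case of the complement of a smooth hypersurface of degree $d\geq n+1$ in $\PP^{n}$. They say nothing in the log Fano range $d\leq n$, where the complement is covered by affine lines.

Among varieties covered by affine lines, cancellation often fails, as the surfaces of Danielewski \cite{Da} show. It fails in particular for the complements of certain reducible hypersurfaces: examples were found by Jelonek \cite{Je} in large dimensions and by Dubouloz \cite{Du1} in dimension three. In the other direction, cancellation holds for $m=1$ whenever $U$ has no nontrivial action of the additive group $\Ga$ \cite{CML}, and Cheltsov, Dubouloz and Park \cite{CDP} studied this rigidity property for complements of hypersurfaces. But rigidity does not imply cancellation for $m=2$, even for smooth surfaces \cite{Du2}.

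We show here that, for $d\geq5$, the complement of a very general hypersurface of degree $d$ in $\PP^{n}$ has the strong cancellation property for every $n$. The bound $d\geq n+1$ is thus replaced by an absolute constant, which does not even depend on the ambient variety: the result holds inside every irreducible projective variety $X\subset\PP^{N}$. We also treat quartics when $\dim X$ is not one of $4,5,6,7,8,9,12$. The statement is false for hyperplanes and quadrics. We leave open the case of cubics and these seven quartic cases.

Our tools come from the study of stable rationality. We use the specialization method of Voisin \cite{Vo} and Colliot-Th\'el\`ene and Pirutka \cite{CTP}, in the form for open varieties developed by Lange and Schreieder \cite{LS}, together with Schreieder's idea \cite{Sch} of pairing the diagonal with an unramified class which vanishes on the boundary. Degenerations with a component fibered in quadrics were used by B\"ohning, Graf von Bothmer, Pirutka and Zhang \cite{BBPZ} to prove stable irrationality of very general quartics of unbounded dimension. None of these results applies to an open subset of $\PP^{n}$, which is rational. We work instead on its cyclic cover, and we exhibit a degeneration of this cover carrying an unramified class which vanishes on the whole boundary, ramification divisor included.

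As an application, we find that all algebraic sprays on these complements are trivial. So they are not algebraically elliptic in the sense of Gromov \cite{Gr}, however large the dimension is with respect to the degree.

\section{Complements of hypersurfaces with the strong cancellation property}

Let $X\subset\PP^{N}$ be an irreducible complex projective variety of dimension $n\geq1$, and fix a countable algebraically closed subfield $k_{0}\subset\C$ over which it is defined. We call a hypersurface $Y=\{F=0\}\subset\PP^{N}$ \emph{very general} if $F$ can be chosen with coefficients algebraically independent over $k_{0}$. The Makar-Limanov invariant $\ML(U)$ of an affine variety $U$ is the ring of regular functions fixed by all $\Ga$-actions on $U$.

If $V$ is an irreducible variety over an algebraically closed field $k$, with function field $K$, then its generic point defines a $K$-rational point of $V_{K}$. We denote by
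\[
\delta_{V}\in\CH_{0}(V_{K})
\]
the class of this point. We do not assume that $V$ is complete.

\begin{thm}\label{thm:main}
Assume that $d\geq5$, or that $d=4$ and $n\notin\{4,5,6,7,8,9,12\}$. Let $Y\subset\PP^{N}$ be a very general hypersurface of degree $d$, and let $U$ be $X\setminus Y$ or any nonempty affine open subset of it. Then the following hold.
\begin{enumerate}
\item[(a)] The only morphism $\Phi:U\times\A^{1}\rightarrow U$ with $\Phi(\cdot,0)=\mathrm{id}_{U}$ is the projection.
\item[(b)] $\ML(U\times\A^{m})=\OO(U)$ for every $m\geq0$.
\item[(c)] For every variety $Z$ and every $m\geq1$, every isomorphism $U\times\A^{m}\simeq Z\times\A^{m}$ lies over an isomorphism $U\simeq Z$.
\end{enumerate}
\end{thm}

\begin{proof}
We first reduce to (a). Let $\sigma$ be a $\Ga$-action on $U\times\A^{m}$. For every $a\in\A^{m}$, assertion (a) applies to the morphism $(u,\tau)\mapsto\mathrm{pr}_{U}(\sigma(\tau,(u,a)))$. So $\mathrm{pr}_{U}$ is $\sigma$-invariant, and $\OO(U)\subset\ML(U\times\A^{m})$. The translations of $\A^{m}$ give the reverse inclusion, whence (b). In the situation of (c), the variety $Z$ is affine, and applying (b) to the translations of $Z\times\A^{m}$ we get $\OO(U)\subset\OO(Z)$. These two rings have the same transcendence degree, and $\OO(U)$ is algebraically closed in $\OO(U\times\A^{m})$. So they are equal, which gives (c).

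Suppose that $d\geq n+1$, where the argument is classical. Let $\widetilde{X}\rightarrow X$ be a resolution of singularities defined over $k_{0}$. The pull-back $\widetilde{Y}$ of $Y$ is smooth by Bertini's theorem, and the ramification formula for a general linear projection $\widetilde{X}\rightarrow\PP^{n}$ shows that $H^{0}(\widetilde{X},K_{\widetilde{X}}+\widetilde{Y})\neq0$. So $\widetilde{X}\setminus\widetilde{Y}$ has nonnegative logarithmic Kodaira dimension, and no nonconstant image of $\A^{1}$ passes through a very general point of it. If $\Phi$ were not the projection, then the curves $\Phi(u,\cdot)$, for general $u$, would lift to such curves. This proves (a) in this case.

From now on we assume that $d\leq n$. Thus
\begin{equation}\label{eq:range}
d\geq5\ \text{ and }\ n\geq5,\qquad\text{or}\qquad d=4,\ \ n\geq10\ \text{ and }\ n\neq12.
\end{equation}

\smallskip
\emph{Passing to the cyclic cover.} We lift curves from $X\setminus Y$ to a cyclic cover, as is done for $\Ga$-actions in \cite{Du1}. Let $V$ be the subscheme with equation $F=1$ of the affine cone over $X$. It is a finite \'etale cover of $X\setminus Y$ of degree $d$.

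Choose a smooth $k_{0}$-point $o$ of $X$. After a linear change of coordinates over $k_{0}$, we may assume that $o$ is the origin of a standard affine chart $\A^{N}$ with coordinates $T_{1},\ldots,T_{N}$, and that $T_{1},\ldots,T_{n}$ are local parameters of $X$ at $o$. Let $X^{\circ}\subset X\cap\A^{N}$ be a smooth affine open neighborhood of $o$, defined over $k_{0}$, on which $T_{1},\ldots,T_{n}$ have no other common zero. For a polynomial $f(T)$ of degree at most $d$ with coefficients in an extension of $k_{0}$, we put
\[
W(f)=\{w^{d}=f\}\subset X^{\circ}\times\Gm.
\]
Call $f$ \emph{generic} if all its coefficients are algebraically independent over $k_{0}$. A generic $f$ vanishes simply along a divisor of $X^{\circ}$, so $W(f)$ is geometrically integral by Eisenstein's criterion. For $f=F(1,T)$, the map $(T,w)\mapsto w^{-1}(1,T)$ identifies $W(f)$ with the inverse image of $X^{\circ}\setminus Y$ in $V$. In particular $V$ is integral, and $\delta_{V}$ restricts to $\delta_{W(f)}$.

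Suppose that (a) fails, and let $K=\C(V)$. Then $\Phi$ induces a nonconstant morphism $\gamma:\A_{K}^{1}\rightarrow(X\setminus Y)_{K}$ such that $\gamma(0)$ is the image of the generic point of $V$. It is given by polynomials $\gamma_{0},\ldots,\gamma_{N}$ without common zero, and $F(\gamma_{0},\ldots,\gamma_{N})$ is constant since it has no zero. After multiplying the $\gamma_{i}$ by a common element of $K^{*}$, we may assume that $(\gamma_{0}(0),\ldots,\gamma_{N}(0))$ is the generic point of $V$. The constant is then $1$, and we obtain a nonconstant morphism $\widetilde{\gamma}:\A_{K}^{1}\rightarrow V_{K}$. It is finite because $V$ is affine. Since $[0]=0$ in $\CH_{0}(\A_{K}^{1})$, it follows that $\delta_{V}=\widetilde{\gamma}_{*}[0]=0$.

It is therefore enough to show that $\delta_{W(f)}\neq0$ for generic $f$. Any two such varieties, taken over algebraically closed fields, are obtained by extension of scalars from a single variety over the algebraic closure of a purely transcendental extension of $k_{0}$. By Lemma \ref{lem:special}(i) below, it suffices to treat one generic $f$ over one algebraically closed field.

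\smallskip
\emph{The degeneration.} Let $\lambda$ be an indeterminate and let $g(T)$ be the polynomial of degree $d$ whose coefficients are further independent indeterminates. Let $k$ be an algebraic closure of the field which they all generate over $k_{0}$, and let $R=k[t]_{(t)}$. In the range \eqref{eq:range}, Lemma \ref{lem:equations} provides polynomials
\[
E_{j},\ M_{j},\ G_{j},\ A_{ij}\in\Q(\lambda)[\xi_{1},\ldots,\xi_{n}],\qquad1\leq j\leq s,\quad1\leq i<j,
\]
such that $E_{1},\ldots,E_{s}$ define a smooth subscheme $S\subset\A_{k}^{n}$ of codimension $s$, and
\begin{equation}\label{eq:G}
\deg G_{j}\leq d,\qquad G_{j}=M_{j}E_{j}^{2}+\sum_{i<j}A_{ij}E_{i}.
\end{equation}
Put $\rho_{j}=3^{s-j}$, so that $\rho_{i}>2\rho_{j}$ for $i<j$, and consider
\[
f=1+\sum_{j=1}^{s}t^{-2\rho_{j}}G_{j}(T_{1}/t,\ldots,T_{n}/t)+t\,g(T)\ \in\ k(t)[T].
\]
This polynomial has degree at most $d$. It is generic because of its last term.

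Let $\mathcal{A}$ be the closed subscheme of $X^{\circ}\times\A^{n}\times\A^{s}\times\Spec(R)$ defined by
\[
T_{i}=t\,\xi_{i}\quad(1\leq i\leq n),\qquad E_{j}(\xi)=t^{\rho_{j}}e_{j}\quad(1\leq j\leq s).
\]
Its generic fiber is $X_{k(t)}^{\circ}$ and its special fiber is $\{o\}\times S\times\A^{s}$. Along the latter, the relative differentials of the $n+s$ equations are $dT_{1},\ldots,dT_{n},dE_{1},\ldots,dE_{s}$, which are linearly independent. So $\mathcal{A}$ is smooth over $R$. By \eqref{eq:G}, the function $f$ extends to the regular function
\[
\widetilde{f}=1+\sum_{j=1}^{s}M_{j}e_{j}^{2}+\sum_{i<j}t^{\rho_{i}-2\rho_{j}}A_{ij}e_{i}+t\,g(T)
\]
on $\mathcal{A}$. The scheme $\mathcal{W}=\{w^{d}=\widetilde{f}\}\subset\mathcal{A}\times\Gm$ is \'etale over $\mathcal{A}$, hence smooth over $R$. Its generic fiber is $W(f)$, and its special fiber is
\[
W_{0}=\Bigl\{w^{d}-1=\sum_{j=1}^{s}M_{j}e_{j}^{2}\Bigr\}\subset S\times\A^{s}\times\Gm.
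\]
By Lemma \ref{lem:equations}(i), the variety $W_{0}$ is of the type considered in Lemma \ref{lem:cycle}. So it is integral and $\delta_{W_{0}}\neq0$. Lemma \ref{lem:special}(ii) now gives $\delta_{W(f)}\neq0$ over an algebraic closure of $k(t)$, as required.
\end{proof}

\begin{rem}
Let $X=\PP^{n}$ and $d\leq n$. For a line through a given point of $U=\PP^{n}\setminus Y$, meeting $Y$ in a single point amounts to $d-1$ homogeneous equations on $\PP^{n-1}$. So there is an affine line in $U$ through every closed point. By the proof above, there is none through the generic point which is defined over $\C(U)$. This cannot be seen on the zero-cycles of $U$ itself, since $\CH_{0}(U_{K})=0$ for every field $K\supset\C$. The passage to the cyclic cover is therefore essential.
\end{rem}

\begin{rem}
The theorem applies to the principal open subset $\{f\neq0\}$ of any irreducible affine variety in $\A^{N}$, when $f$ is a very general polynomial of degree at least five. Some hypothesis on $f$ besides its degree is needed, in view of the examples in \cite{Du1}. The degree cannot be lowered to two either. For $n\geq2$, the complement $U$ of a smooth quadric in $\PP^{n}$ has a nontrivial $\Ga$-action $\sigma$, coming from $\mathrm{SO}_{n+1}$, and the automorphism $(u,\tau)\mapsto(\sigma(\tau,u),\tau)$ of $U\times\A^{1}$ lies over no automorphism of $U$.
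\end{rem}

An \emph{algebraic spray} on a smooth variety $U$ consists of an algebraic vector bundle $p:\mathcal{E}\rightarrow U$ and a morphism $\varphi:\mathcal{E}\rightarrow U$ which agrees with $p$ on the zero section. Following Gromov \cite{Gr}, one calls $U$ \emph{algebraically elliptic} if it has a spray whose restriction to every fiber of $p$ is a submersion at the origin. Complements of hyperplanes and of smooth quadrics in $\PP^{n}$, $n\geq2$, have this property. In higher degree we obtain the opposite behavior.

\begin{cor}
Under the hypotheses of Theorem \ref{thm:main}, assume that $X$ is smooth. Then every algebraic spray on $X\setminus Y$ satisfies $\varphi=p$. In particular, the complement of a very general hypersurface of degree $d\geq5$ in $\PP^{n}$ is not algebraically elliptic, for any $n\geq1$.
\end{cor}

\begin{proof}
Since $X\setminus Y$ is affine, every vector of $\mathcal{E}$ is a value of a global section $\theta$. Theorem \ref{thm:main}(a), applied to $(u,\tau)\mapsto\varphi(\tau\theta(u))$, gives $\varphi(\theta(u))=u$.
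\end{proof}

\section{Zero-cycles on some affine quadric bundles}

We now prove the three lemmas used above. In this section $k$ is an algebraically closed field of characteristic zero, and $\lambda\in k$ is transcendental over $\Q$. For $r\geq2$, let $x_{1},\ldots,x_{r}$ be the coordinates of $\Gm^{r}$, and put
\[
x_{r+1}=1,\qquad u_{i}=x_{i+1}/x_{i}\quad(1\leq i\leq r),\qquad Q=\lambda+x_{1}+u_{1}+\cdots+u_{r}.
\]
Note that $x_{1}u_{1}\cdots u_{r}=1$. The variety
\[
S_{r}=\{y^{2}=Q\}\subset\Gm^{r}\times\A^{1}
\]
is smooth, because the critical values of $Q-\lambda$ are algebraic numbers. It is irreducible, because $Q$ has a simple pole along $x_{r}=0$.

By a \emph{monomial} we mean a Laurent monomial in $x_{1},\ldots,x_{r}$. Its \emph{parity} is the set of indices $i$ for which the exponent of $x_{i}$ is odd. Since $r\geq2$, the monomials $1,x_{1},u_{1},\ldots,u_{r}$ have pairwise distinct parities, namely $\emptyset,\{1\},\{1,2\},\ldots,\{r-1,r\},\{r\}$.

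\begin{lem}\label{lem:cycle}
Let $d\geq3$ and $s\geq2$, and let $M_{1}=1,M_{2},\ldots,M_{s}$ be monomials with pairwise distinct parities. Then
\[
W_{0}=\Bigl\{w^{d}-1=\sum_{j=1}^{s}M_{j}e_{j}^{2}\Bigr\}\subset S_{r}\times\A^{s}\times\Gm
\]
is a smooth irreducible affine variety, and $\delta_{W_{0}}\neq0$.
\end{lem}

\begin{proof}
For $1\leq j\leq s$, let $W^{(j)}\subset W_{0}$ be defined by $e_{j+1}=\cdots=e_{s}=0$. It is \'etale over $S_{r}\times\A^{j}$, hence smooth. It is irreducible, being the double cover of $S_{r}\times\A^{j-1}\times\Gm$ obtained by adjoining a square root $e_{1}$ of the nonsquare $w^{d}-1-\sum_{i=2}^{j}M_{i}e_{i}^{2}$. We have $W^{(s)}=W_{0}$ and $W^{(1)}=S_{r}\times C$, where $C$ is the curve $\{e_{1}^{2}=w^{d}-1,\ w\neq0\}$.

Let $L=k(W_{0})$ and let $\zeta\neq1$ be a $d$-th root of unity. We write $H^{q}(\cdot)$ for Galois cohomology with coefficients in $\mathbb{Z}/2$, and we consider
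\[
h=\frac{w-1}{w-\zeta},\qquad\beta=(x_{1},\ldots,x_{r})\in H^{r}(L),\qquad\alpha=(h)\cup\beta\in H^{r+1}(L).
\]
The class $\alpha$ is modeled on the usual Brauer class of a Ch\^atelet surface. Recall that if $\widehat{L}$ is a complete discretely valued field with residue field $\kappa$ of characteristic zero, then there is a natural injection
\begin{equation}\label{eq:inj}
H^{q}(\kappa)\hookrightarrow H^{q}(\widehat{L}),
\end{equation}
which sends the symbol of the residues of $q$ units to the symbol of these units.

\smallskip
\emph{Step 1: the class $\alpha$ is nonzero.} For $j\geq2$, the variety $W^{(j-1)}$ is a prime divisor of $W^{(j)}$ along which $h,x_{1},\ldots,x_{r}$ are units. By \eqref{eq:inj}, it suffices to show that the symbol $(h,x_{1},\ldots,x_{r})$ is nonzero over $k(S_{r}\times C)$. We do this by letting $\lambda$ tend to infinity, in the manner of Gabber's appendix to \cite{CTG}.

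Choose an algebraically closed subfield $k_{1}\subset k$, not containing $\lambda$, such that $k$ is algebraic over $k_{1}(\lambda)$. Put $\varepsilon=\lambda^{-1}$ and
\[
\kappa=k_{1}(C)(x_{1},\ldots,x_{r}),\qquad P=\bigcup_{j\geq1}\kappa((\varepsilon^{1/j})).
\]
The field $k$ embeds over $k_{1}(\lambda)$ into the algebraically closed field $\bigcup_{j}k_{1}((\varepsilon^{1/j}))$, which is linearly disjoint from $\kappa$ over $k_{1}$. Hence $k(C)(x_{1},\ldots,x_{r})$ embeds into $P$. So does $k(S_{r}\times C)$, because
\[
Q=\varepsilon^{-1}\bigl(1+\varepsilon(x_{1}+u_{1}+\cdots+u_{r})\bigr)
\]
is a square in $P$. By \eqref{eq:inj}, the map $H^{r+1}(\kappa)\rightarrow H^{r+1}(P)$ is injective, and it remains to see that our symbol is nonzero over $\kappa$. Its iterated residue along $x_{r}=0,\ldots,x_{1}=0$ is $(h)\in H^{1}(k_{1}(C))$. Since $d\geq3$, neither $h$ nor $h\cdot(w^{d}-1)$ is a square in $k_{1}(w)$. So $h$ is not a square in $k_{1}(C)$, and $\alpha\neq0$.

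\smallskip
\emph{Step 2: a vanishing criterion.} Let $v$ be a discrete valuation of $L$ which is trivial on $k$, with completion $\widehat{L}$. Let $\mu_{1},\ldots,\mu_{p}$ be monomials with pairwise distinct parities, and let $a_{1},\ldots,a_{p}\in\widehat{L}$, not all zero. We claim that
\begin{equation}\label{eq:crit}
v\Bigl(\sum_{i}\mu_{i}a_{i}^{2}\Bigr)>\min_{i}v(\mu_{i}a_{i}^{2})\quad\Longrightarrow\quad\beta=0\ \text{ in }H^{r}(\widehat{L}).
\end{equation}
Indeed, let $b$ be the sum and let $i$ realize the minimum. By Hensel's lemma, $\mu_{i}a_{i}^{2}-b=\mu_{i}a^{2}$ for some nonzero $a\in\widehat{L}$. So the form $\langle\mu_{1},\ldots,\mu_{p}\rangle$ is isotropic over $\widehat{L}$. As the parities are distinct, it is isometric to a subform of the Pfister form $\bigotimes_{i=1}^{r}\langle1,x_{i}\rangle$. Since $-1$ is a square, the symbol attached to this Pfister form is $\beta$. The claim follows because the symbol of an isotropic Pfister form is zero \cite{EL}.

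\smallskip
\emph{Step 3: the class $\alpha$ is unramified and vanishes on the boundary.} By Hironaka's theorem, $W_{0}$ is an open subset of a smooth projective variety $\overline{W}$ whose boundary $\overline{W}\setminus W_{0}$ is a union of smooth prime divisors. Let $D$ be one of them and let $v$ be its valuation. We show that $\alpha=0$ in $H^{r+1}(\widehat{L})$. Since $v$ has no center on the affine variety $W_{0}$, and since $y$ is integral over $k[x_{1}^{\pm1},\ldots,x_{r}^{\pm1}]$, one of the following three cases occurs.
\begin{enumerate}
\item[(1)] Some $v(x_{i})$ is nonzero. Then $x_{1},u_{1},\ldots,u_{r}$ are not all units. As their product is $1$, one of them has negative valuation. So \eqref{eq:crit} applies to the relation
\[
(\sqrt{-1}\,y)^{2}+x_{1}+u_{1}+\cdots+u_{r}=-\lambda.
\]
\item[(2)] $v(w)\neq0$. Then $h$ is a unit whose residue is $1$ or $\zeta^{-1}$, so that $h$ is a square in $\widehat{L}$.
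\item[(3)] The functions $w,x_{1},\ldots,x_{r}$ are units and some $v(e_{j})$ is negative. Then \eqref{eq:crit} applies to the relation $\sum_{j}M_{j}e_{j}^{2}=w^{d}-1$.
\end{enumerate}
In each case $\alpha$ vanishes over $\widehat{L}$. In particular it has no residue along $D$.

Now let $v$ be the valuation of a prime divisor of $W_{0}$. The $x_{i}$ are units, so $\alpha$ has no residue at $v$ if $h$ is a unit. Otherwise $v(w^{d}-1)>0$. The locus $e_{1}=\cdots=e_{s}=0$ has codimension $s\geq2$ in $W_{0}$, so $\min_{j}v(M_{j}e_{j}^{2})=0$. By \eqref{eq:crit} again, $\alpha$ vanishes over $\widehat{L}$.

Thus $\alpha$ belongs to the unramified cohomology group $H_{\mathrm{nr}}^{r+1}(\overline{W})$. By \cite{BO}, the group $H_{\mathrm{nr}}^{q}(Z)\subset H^{q}(k(Z))$ of a smooth irreducible variety $Z$ is the group of global sections of the Zariski sheaf associated with \'etale cohomology. It is therefore contravariant for all morphisms of smooth varieties. For a boundary divisor $D$, the restriction $\alpha|_{D}\in H_{\mathrm{nr}}^{r+1}(D)\subset H^{r+1}(k(D))$ is sent by \eqref{eq:inj} to the image of $\alpha$ in $H^{r+1}(\widehat{L})$. Hence $\alpha|_{D}=0$.

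\smallskip
\emph{Step 4: conclusion.} Let $\alpha_{L}$ be the pull-back of $\alpha$ to $\overline{W}_{L}$. Since $\overline{W}_{L}$ is smooth and proper, the rule which sends a closed point $z$ to $\mathrm{cor}_{L(z)/L}(\alpha_{L}|_{z})$ defines a homomorphism
\[
\CH_{0}(\overline{W}_{L})\longrightarrow H^{r+1}(L),
\]
see \cite[\S2.4]{Me}. By Step 3, it kills all zero-cycles supported on the boundary. By the localization sequence, it factors through $\CH_{0}((W_{0})_{L})$. It sends $\delta_{W_{0}}$ to $\alpha$, which is nonzero by Step 1.
\end{proof}

The next lemma is the reason why the degree can be kept independent of the dimension.

\begin{lem}\label{lem:equations}
Let $(d,n)$ be as in \eqref{eq:range}. Then there exist integers $r,s\geq2$ with $r+s=n$ and polynomials $E_{j},M_{j},G_{j}$, $1\leq j\leq s$, in $n$ variables over $\Q(\lambda)$, with the following properties.
\begin{enumerate}
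\item[(i)] The subscheme $\{E_{1}=\cdots=E_{s}=0\}$ of $\A_{k}^{n}$ is isomorphic to $S_{r}$, in such a way that the $M_{j}$ restrict to monomials with pairwise distinct parities. Moreover $M_{1}=1$.
\item[(ii)] $\deg G_{j}\leq d$ and $G_{j}\equiv M_{j}E_{j}^{2}$ modulo $(E_{1},\ldots,E_{j-1})$.
\end{enumerate}
\end{lem}

\begin{proof}
We now regard $x_{1},\ldots,x_{r},u_{1},\ldots,u_{r},y$ as independent variables, keeping the convention $x_{r+1}=1$. Thus $Q$ is a polynomial of degree one. The equations $x_{i}u_{i}=x_{i+1}$, $1\leq i\leq r$, force all the $x_{i}$ to be invertible. Together with $y^{2}=Q$, they define a closed subscheme of $\A^{2r+1}$ isomorphic to $S_{r}$.

Suppose that $d\geq5$. Write $n=2r+1$ or $n=2r+2$, with $r\geq2$. We take
\[
E_{i}=x_{i}u_{i}-x_{i+1}\quad(1\leq i\leq r),\qquad E_{r+1}=y^{2}-Q,\qquad(M_{1},\ldots,M_{r+1})=(1,x_{1},\ldots,x_{r}).
\]
If $n$ is even, we add a variable $z$ and put $E_{r+2}=z$ and $M_{r+2}=x_{1}x_{2}$. The parities are distinct, and the polynomials $G_{j}=M_{j}E_{j}^{2}$ have degree at most five.

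Suppose now that $d=4$. Write $n=3r+1+c$ with $c\in\{0,1,2\}$. By \eqref{eq:range} we have $r\geq3$, and $r\geq4$ if $c=2$. We use the additional variables $p_{1},\ldots,p_{r-1},q$ and $z_{1},\ldots,z_{c}$. The polynomials are listed in order in the following table. The pair of rows containing $i$ is repeated for $i=1,\ldots,r-1$ successively, and the row containing $z_{j}$ is present only if $j\leq c$.
\[
\renewcommand{\arraystretch}{1.25}
\begin{array}{l|l|l|l}
E & M & G & \text{parity of }M\\
\hline
x_{1}u_{1}-x_{2} & 1 & E^{2} & \emptyset\\
\hline
u_{i}x_{i+1}-p_{i} & x_{i} & E\cdot(x_{i+1}^{2}-x_{i}p_{i}) & \{i\}\\
x_{i+1}u_{i+1}-x_{i+2} & u_{i} & E\cdot(p_{i}u_{i+1}-u_{i}x_{i+2}) & \{i,i+1\}\\
\hline
x_{r}y-q & x_{1}u_{r} & x_{1}(x_{r}y^{2}-2qy+u_{r}q^{2}) & \{1,r\}\\
y^{2}-Q & x_{r} & E\cdot(qy-x_{r}Q) & \{r\}\\
\hline
z_{1} & x_{1}u_{2} & x_{1}u_{2}z_{1}^{2} & \{1,2,3\}\\
z_{2} & x_{1}x_{3} & x_{1}x_{3}z_{2}^{2} & \{1,3\}
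\end{array}
\]
There are $2r+1+c=n-r$ equations. They consist of the equations of $S_{r}$ and of equations which eliminate the additional variables. The parities are pairwise distinct by the conditions on $r$, which proves (i).

Every $G$ has degree at most four. In the first row and in the last two, $G=ME^{2}$. In the four others, the congruence $G\equiv ME^{2}$ follows from the immediately preceding equation, which reads respectively
\[
x_{i}u_{i}=x_{i+1},\qquad u_{i}x_{i+1}=p_{i},\qquad x_{r}u_{r}=1,\qquad x_{r}y=q.
\]
This proves (ii).
\end{proof}

The last lemma is standard in the specialization method, see \cite{Vo,CTP,LS}. We give the argument to make it clear that no properness is required.

\begin{lem}\label{lem:special}
Let $k$ be any algebraically closed field of characteristic zero.
\begin{enumerate}
\item[(i)] Let $V$ be an irreducible $k$-variety and let $k'\supset k$ be algebraically closed. Then $\delta_{V}=0$ if and only if $\delta_{V_{k'}}=0$.
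\item[(ii)] Let $\mathcal{W}$ be a smooth affine scheme of finite type over $R=k[t]_{(t)}$ with geometrically integral fibers. If the class $\delta$ of its geometric generic fiber is zero, then so is that of its special fiber $W_{0}$.
\end{enumerate}
\end{lem}

\begin{proof}
For a separated scheme of finite type over a discrete valuation ring, there is a specialization homomorphism from the group $\CH_{0}$ of the generic fiber to that of the special fiber \cite[\S20.3]{Fu}. It sends the generic point of a section to the closed point of that section.

(i) One implication follows by extension of scalars. Conversely, if $\delta_{V_{k'}}=0$, then $\delta_{V}$ becomes zero over $k(V\times B)$ for some smooth irreducible $k$-variety $B$. After shrinking $B$, choose a chain $B=B_{0}\supset B_{1}\supset\cdots$ of smooth irreducible subvarieties, each a divisor in the preceding one, which ends with a point. Specializing successively along the divisors $V\times B_{i+1}\subset V\times B_{i}$, we get $\delta_{V}=0$.

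(ii) The class $\delta$ already vanishes after a finite extension of $k(t)$. Replace $R$ by the localization of its integral closure in this extension at a maximal ideal. This does not change $W_{0}$. The local ring $A$ of $\mathcal{W}$ at the generic point of $W_{0}$ is a discrete valuation ring. Its fraction field is the function field of the generic fiber, and its residue field is $k(W_{0})$. The morphism $\Spec(A)\rightarrow\mathcal{W}$ defines a section of $\mathcal{W}\times_{R}A$, whose generic and closed points represent the classes $\delta$ of the two fibers. The first class is zero, hence so is the second.
\end{proof}

\end{document}
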